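\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Multiplicative $q$-hypergeometric series are automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
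Ramanujan's function $\sigma$ and its relatives are $q$-hypergeometric series whose coefficients are governed by Hecke characters of quadratic fields. We prove a converse. Suppose that a $q$-hypergeometric series, in any number of summation variables, has multiplicative coefficients which are nonzero at a positive proportion of the primes. Then, up to a shift and finitely many Euler factors, its Dirichlet series is a product of at most two Dirichlet $L$-functions, or the $L$-function of a holomorphic newform, or that of a Maass newform of eigenvalue $1/4$. In particular, the series counting the ideals of a number field is $q$-hypergeometric only if the degree is at most two.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Write $(x)_n=(x;q)_n:=\prod_{i=0}^{n-1}(1-xq^i)$. The coefficients of
$$
\sigma(q):=\sum_{n\geq0}\frac{q^{n(n+1)/2}}{(-q)_n},\qquad
\sigma^*(q):=2\sum_{n\geq1}\frac{(-1)^nq^{n^2}}{(q;q^2)_n}
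$$
are determined by the arithmetic of $\Q(\sqrt6)$, as Andrews, Dyson and Hickerson \cite{ADH} discovered. Cohen \cite{Co} identified the coefficients of $q\sigma(q^{24})+q^{-1}\sigma^*(q^{24})$ with those of a Hecke $L$-series, and hence with those of a Maass form of eigenvalue $1/4$. Dyson \cite{Dy} predicted that this pair belongs to a larger structure of $q$-series with multiplicative coefficients, and asked what that structure is.

Many examples have been found since. Our starting point is the paper of Bringmann and Kane \cite{BK}, which attaches eight series to $\Q(\sqrt2)$ and $\Q(\sqrt3)$. Other examples are in \cite{CFLZ,LO}, infinite families of Maass forms are in \cite{BLR}, and the modular properties of such series are explained in \cite{LNR,Za,Zw}. These works start from particular series and find automorphic forms behind them. They leave open whether a $q$-hypergeometric series can be multiplicative for some other reason, for instance because it counts ideals in a cubic field. Converse theorems are known for other classes of series: rational, algebraic and $D$-finite series (S\'ark\"ozy, B\'ezivin, and Bell, Bruin and Coons \cite{BBC}), and Mahler series \cite{BS}.

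We prove such a theorem for $q$-hypergeometric series in a wide sense. Let $\HH$ and $\HH^-$ be the upper and lower half-planes, and put $e(x):=e^{2\pi ix}$ and $q^x:=e(x\tau)$.

\begin{definition}\label{def}
A \textbf{$q$-hypergeometric series} is a finite linear combination, with algebraic coefficients, of series
$$
\sum_{n\in C\cap\Z^r}P(n)\,e(\alpha\cdot n)\,q^{Q(n)}\prod_{i=1}^{l}\left(\zeta_iq^{a_i};q^{d_i}\right)_{L_i(n)}^{\pm1}\qquad(\tau\in\HH).
$$
Here $C$ is a rational polyhedron, $\alpha\in\Q^r$, the $\zeta_i$ are roots of unity, and $a_i,d_i\in\Q_{>0}$. The polynomials $P,Q$ are rational, $\deg Q\leq2$, and $Q\to+\infty$ on $C\cap\Z^r$. Each $L_i$ is either $\infty$ or an affine function mapping $C\cap\Z^r$ to $\N_0$.
\end{definition}

This class contains $\sigma$, $\sigma^*$, the series of \cite{BK}, and all Nahm sums. Our main result needs no hypothesis on the growth of the coefficients, on the shape of the Euler factors, or on functional equations.

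\begin{theorem}\label{main}
Let $f=\sum_{n\geq1}a(n)q^n$ be a $q$-hypergeometric series. Suppose that $a$ is multiplicative and that $a(p)\neq0$ for a set of primes of positive upper density. Then, apart from finitely many Euler factors, $\sum a(n)n^{-s}$ is one of the following, with $m,m'\in\Z$:
\begin{enumerate}
\item $L(s-m,\chi)$, for a Dirichlet character $\chi$;
\item $L(s-m,\chi)L(s-m',\chi')$, for Dirichlet characters $\chi,\chi'$;
\item $L(s-m,F)$, for a holomorphic newform $F$ of integral weight;
\item $L(s-m,F)$, for a Maass newform $F$ of weight $0$ and eigenvalue $1/4$.
\end{enumerate}
\end{theorem}
\noindent
Cohen's example is of type (4), and the multiplicative series obtained from \cite{BK} are of type (2). The proof also shows that $f$ is a derivative of a holomorphic quantum modular form.

\begin{theorem}\label{quantum}
Let $f$ be as in Theorem \ref{main}, and not a rational function of $q$. There are integers $m\geq0$, $k$, $M$ and a sign $\epsilon$ such that $g:=\sum a(n)n^{-m}q^n$ has the following property. For every $\gamma=\mat abcd\in\Gamma(M)$ with $c>0$, the functions
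$$
\psi^+_\gamma:=(c\tau+d)^{-k}g(\gamma\tau)-g(\tau),\qquad
\psi^-_\gamma:=(-c\tau-d)^{-k}g(\gamma\tau)-\epsilon g(\tau)
$$
extend holomorphically to the cut planes $\pm(c\tau+d)\notin(-\infty,0]$.
\end{theorem}

None of the four types can be omitted.

\begin{proposition}\label{converse}
Let $m,m'\geq0$. Every Dirichlet series of type (1), (2) or (3) comes from a $q$-hypergeometric series. So does every series of type (4) for which $F$ belongs to a finite order Hecke character of a real quadratic field.
\end{proposition}

Theorem \ref{main} explains why only quadratic fields have appeared in this subject.

\begin{corollary}\label{fields}
Let $\xi$ be a Hecke character of finite order of a number field $K$. Then $\sum_{\mathbf a\subset O_K}\xi(\mathbf a)q^{\mathcal N(\mathbf a)}$ is $q$-hypergeometric if and only if $[K:\Q]\leq2$. No Artin $L$-function over $\Q$ of degree at least $3$ comes from a $q$-hypergeometric series.
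\end{corollary}

When the coefficients are small integers, as for $\sigma$, a Galois representation is always responsible.

\begin{corollary}\label{galois}
In Theorem \ref{main}, suppose that $a(n)\in\Z$ and $a(n)=O(n^\theta)$ with $\theta<1/2$. Then there is an Artin representation $\rho$ of $\operatorname{Gal}(\overline\Q/\Q)$, of dimension $1$ or $2$, with $a(p)=\operatorname{tr}\rho(\operatorname{Frob}_p)$ for all but finitely many $p$.
\end{corollary}

We do not decide whether non-dihedral Maass forms, or negative shifts, actually occur. Nor do we classify the multiplicative series excluded by the density hypothesis, such as $\sum_{n\geq1}q^{n^2}$.

In Section \ref{state} we prove an auxiliary finiteness property of the functions $f(\gamma\tau)$, valid for all $q$-hypergeometric series. Section \ref{proofs} contains the main argument. There we show that multiplicativity forces the resulting cocycle on $\mathrm{SL}_2(\Z)$ to extend to a dense subgroup of $\mathrm{SL}_2(\R)$, and that this determines it. Section \ref{real} proves Proposition \ref{converse}.

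\section{State integrals and finite rank}\label{state}

Put $\Gamma:=\mathrm{SL}_2(\Z)$, $S:=\mat0{-1}10$, $T^x:=\mat1x01$, $\bar T^y:=\mat10y1$, and $\PP:=\PP^1(\R)$. Let $B$ be the group of maps $\tau\mapsto r\tau+x$ with $r\in\Q_{>0}$ and $x\in\Q$.

For an open arc $I\subsetneq\PP$, let $\M(I)$ be the field of meromorphic functions on $\HH\cup I\cup\HH^-$. This defines a sheaf $\M$ on $\PP$. It is a subsheaf of the constant sheaf $\F$ whose stalks consist of all meromorphic functions on $\HH$. The group $\mathrm{GL}_2^+(\Q)$ acts on both by composition. By a \emph{module} we mean a locally free sheaf of $\M$-modules of finite rank, with a compatible action of a congruence subgroup. Submodules and morphisms need only be equivariant for some smaller congruence subgroup. A section of a module over an arc is determined by any one of its germs.

\begin{lemma}\label{free}
Let $V$ be a sheaf of $\M$-modules with an action of a congruence subgroup. If, over some arc, $V$ is a subsheaf of a finitely generated sheaf $U$, then $V$ is a module.
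\end{lemma}
\begin{proof}
A basis of the stalk $U_x$ generates $U$ near $x$, so $U$ is free near a point where $\dim U_x$ is minimal. On that smaller arc a basis of $V_x$ stays independent near $x$, so $V$ is free near a point where $\dim V_x$ is maximal. The translates of any arc under a congruence subgroup cover $\PP$.
\end{proof}

Hence kernels and images of morphisms are modules, and so are sums, products and intersections of submodules of $\F$. A function on $\HH$ has \emph{finite rank} if it is a section over $\R$ of a submodule of $\F$. Such functions form an algebra stable under $B$. This algebra contains the powers of $q$. By the transformation laws of Dedekind and Jacobi, it also contains $(q)_\infty^{\pm1}$ and the Laurent coefficients of $1/\theta(z)$ at torsion points $z=\zeta q^x$, $x\in\Q$. Here $\theta(z):=\sum_{n\in\Z}(-z)^nq^{n(n-1)/2}$.

\begin{proposition}\label{finite}
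Every $q$-hypergeometric series has finite rank.
\end{proposition}

This is a version of the modularity predicted, and proved in examples, by Garoufalidis and Wheeler \cite{GW}. We prove the form we need, using state integrals as in \cite{GK,GW}.

\begin{lemma}\label{normal}
It suffices to prove Proposition \ref{finite} for
\begin{equation}\label{nahm}
F=\sum_{n\in\N_0^r}P(n)\,e(\alpha\cdot n)\frac{q^{\frac12n^TAn+\beta\cdot n}}{(q)_{n_1}\cdots(q)_{n_{r'}}},
\end{equation}
where $0\leq r'\leq r$, $P$ is a monomial, $\alpha,\beta\in\Q^r$, and $A$ is symmetric with entries in $\N_0$ and positive diagonal.
\end{lemma}
\begin{proof}
We claim that $C\cap\Z^r$ is a finite disjoint union of translates of free semigroups, on each of which the quadratic part of $Q$ has a matrix $A$ with
\begin{equation}\label{cone}
A_{ij}\in\N_0,\qquad A_{ij}=0\ \text{ whenever }A_{ii}=A_{jj}=0.
\end{equation}
A decomposition without \eqref{cone} is standard, so assume that $C\cap\Z^r=\N_0^r$. The quadratic part $\langle x,x\rangle$ is nonnegative on the standard simplex and attains its minimum at a rational point $v$. Then $\langle v,w\rangle\geq\langle v,v\rangle\geq0$ for all $w$ in the simplex. Treat the faces not containing $v$ by induction and join them to $v$. This partitions the simplex into relatively open rational simplices whose vertices pair nonnegatively. Bisect every edge joining two isotropic vertices with positive pairing. Taking sufficiently divisible multiples of the vertices as generators proves the claim.

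Now write all products as quotients of infinite products in one base, which we rescale to $q$, and use Euler's identities
$$
(z)_\infty=\sum_{n\geq0}\frac{(-z)^nq^{n(n-1)/2}}{(q)_n},\qquad \frac1{(z)_\infty}=\sum_{n\geq0}\frac{z^n}{(q)_n}.
$$
Only denominators $(q)_L$ remain. Apply the claim, and then expand each $1/(q)_L=(q^{L+1})_\infty/(q)_\infty$ by the first identity. We reach \eqref{nahm}, except that some mutually orthogonal variables, which carry no denominator, have $A_{jj}=0$. Summing over these gives $z$-derivatives of $(1-zq^L)^{-1}$ at torsion points, where $L\geq0$ is an integral linear form in the other variables. Pairing the terms of $\theta(zq^L)$ and using its quasi-periodicity, we have
$$
\frac1{1-zq^L}=\frac{(-z)^Lq^{L(L-1)/2}}{\theta(z)}\sum_{|l|\leq n}(-1)^nq^{n(n+1)/2+lL}z^l .
$$
Insert the Laurent expansion of this identity. The new quadratic terms are at least $(L-n)^2/2$, so the total quadratic form is now positive on the cone of summation minus the origin. Applying the claim and expanding the denominators once more gives \eqref{nahm}. All factors taken out of the sums have finite rank.
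\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
We write $F(\gamma\tau)$ as a limit of integrals which continue to a cut plane and satisfy a recurrence independent of $\gamma$. Fix an even $M$ with $M\alpha,M\beta\in\Z^r$, a sign $\varepsilon$, and $\gamma=\mat abcd\equiv\varepsilon I\pmod M$ with $c>0$. Put $\omega:=c\tau+d\in\C':=\C\setminus(-\infty,0]$ and $\tilde q:=e(\gamma\tau)$.

\emph{The integrand.} For $(x,\nu)\in\C\times\Z/c\Z$ let
$$
X:=e\left(\frac{x-\nu}c\right),\qquad \tilde X:=e\left(\frac{a\nu-x/\omega}c\right).
$$
At the point $[n,m]:=(n+m\omega,n+md)$ we have $X=q^m$ and $\tilde X=\tilde q^{\,n}$. Translation by $[0,1]$, denoted by $\rho$, multiplies $X$ by $q$ and fixes $\tilde X$. Define
$$
K_0:=\frac1{1-X^{-1}},\qquad K_1:=\frac{(\tilde q\tilde X;\tilde q)_\infty}{(X^{-1};q)_\infty},\qquad
\varphi(y):=\frac{(e(-(y+1)/\omega);e(-1/\omega))_\infty}{(e(-y);e(\omega))_\infty}.
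$$
Then $K_1=\prod\varphi((x-n-m\omega)/c)$, over the $c$ pairs $0\leq n,m<c$ with $n+md\equiv\nu$. The function $1/\varphi$ is Faddeev's quantum dilogarithm at $z=-i(y+\frac12+\frac\omega2)/\sqrt\omega$. We use the following facts \cite[Appendix A]{AK}. The function $\varphi$ is meromorphic in $(y,\omega)\in\C\times\C'$, with poles only at $y\in\N_0+\N_0\omega$. For bounded $\im z$, and locally uniformly in $\omega$, it is $O(1)$ as $\re z\to-\infty$ and $O(|e^{-\pi iz^2}|)$ as $\re z\to+\infty$.

In $r$ pairs of variables, put
$$
E:=e\left(\frac{a\,\nu^TA\nu-x^TAx/\omega}{2c}+(\alpha+\beta\,\gamma\tau)\cdot x\right)X^{\varepsilon\beta-c\alpha-a\beta}.
$$
The last exponent lies in $\Z^r$. Since $b$ and $c$ are even, $E$ is well defined, and direct substitution gives
$$
E([n,0])=e(\alpha\cdot n)\,\tilde q^{\frac12n^TAn+\beta\cdot n},\qquad
\frac{E\circ\rho_j}{E}=e(\varepsilon\alpha_j)\,q^{\varepsilon\beta_j-A_{jj}/2}\prod_iX_i^{-A_{ij}}.
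$$
Let $\kappa:=2\sum_{i,j}A_{ij}$. With $\mu\in\Z^r$ to be chosen, set
$$
G_N:=P(x/\omega)\,E\prod_{j\leq r'}K_1(x_j,\nu_j)\prod_{j>r'}K_0(x_j,\nu_j)\prod_{j}\frac{X_j^{\kappa N+\mu_j}}{(qX_j^{-1};q)_N^{\kappa^2}}.
$$
In each variable the poles are points $[n,m]$ with $m\geq0$, and $m\leq N$ if $n<0$.

\emph{The integral.} Write $x=\sqrt\omega\,(\xi\re\sqrt\omega+i\eta)$ with $\xi,\eta$ real. Then $\xi=n/|\omega|+m$ at $[n,m]$. If $-O(1)\leq\xi_j\leq2\kappa N+O(1)$ for all $j$, then away from the poles
$$
\log|G_N|\leq\frac{2\pi\re\sqrt\omega}c\sum_j\Big(\eta_j\big((A\xi)_j-\kappa N-\kappa^2N\mathbf 1_{\eta_j>0}\big)+O(|\eta_j|)\Big)+O_N(1).
$$
This is locally uniform in $\omega$, and only the last constant depends on $N$. So for large $N$ there is exponential decay as $\eta_j\to+\infty$. There is also exponential decay as $\eta_j\to-\infty$, provided that $\xi_j=2\kappa N+O(1)$.

Choose a line $\xi=\xi_0=2\kappa N+O(1)$ through no pole, oriented by increasing $\eta$. Let $Z_{\gamma,N}(\tau)$ be the result of applying to $G_N$, in each variable, the functional
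$$
\sum_{\substack{n\geq0,\ m\in\Z\\ n/|\omega|+m<\xi_0}}\operatorname*{Res}_{[n,m]}\ -\ \frac1{2\pi i}\sum_{\nu}\int_{\xi=\xi_0}dx .
$$
This does not depend on $\xi_0$. It is meromorphic in $\omega$ near any given compact subset of $\C'$ once $N$ is large. Since $\rho$ preserves $n$, the value is unchanged if $G_N$ is replaced by $G_N\circ\rho^l$ with $l\in\Z^r$ bounded.

\emph{The recurrence.} We use Sister Celine's counting argument, as in \cite{WZ}. Take $\mu=0$ and consider the $(D+1)^{r+1}$ functions $G_{N+i}\circ\rho^l$ with $0\leq i,l_j\leq D$. After removal of a common factor they are polynomials, of degree $O(D)$ in each $X_j$ and of bounded degree in $x/\omega$. Their coefficients lie in $\C(q^{1/M},q^N)$ and do not depend on $\gamma$. Such polynomials form a space of dimension $O(D^r)$. For large $D$ we therefore have a nontrivial relation $\sum c_{i,l}\,G_{N+i}\circ\rho^l=0$ with $c_{i,l}\in\C[q^{1/M},q^N]$. For general $\mu$ it yields
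$$
\sum_i\Big(\sum_lc_{i,l}\,q^{-l\cdot\mu}\Big)Z_{\gamma,N+i}=0 .
$$
Choose $\mu$ so that this recurrence is nontrivial. Its extreme coefficients are nonzero for $N\geq N_1$, with $N_1$ independent of $\gamma$. Running it backwards defines all $Z_{\gamma,N}$ with $N\geq N_1$ as meromorphic functions of $\omega\in\C'$.

\emph{The limit.} Fix $\tau\in\HH$ and write $x=u|\omega|+v\omega$ with $u,v$ real. Then $\xi=u+v$ and $|X|=|q|^v$, and the Gaussian in $E$ has size $|q|^{(u^TAu-v^TAv)/2}$. Deform each contour to the broken line through
$$
(u,v)=(u_1,\tfrac12),\quad(u_0,\tfrac12),\quad(u_0,N+\tfrac12),
$$
prolonged downwards and upwards by rays with $\xi$ constant. Here $u_0=-1/(2|\omega|)$, and $u_1=2\kappa N+O(1)$ is chosen so that the lower ray passes midway between two points $[n,0]$. The decay established above permits this deformation. The only residues left are those at $[n,0]$ with $0\leq n<|\omega|(u_1+\frac12)$.

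On this contour $\log|K_1|\leq O(1+|u|+|v|)$. This is clear except on the upper ray. There $|u|\leq v+O(1)$, the numerator is at most $|q|^{-u^2/2-O(v)}$, and the denominator is at least $|q|^{-v^2/2+O(v)}$ away from the points $[n,m]$. Near those points we use the maximum principle.

Write a point of the contour as $(u'+w,v'-w)$, where $(u',v')$ lies on the bounded part and $w\neq0$ only on the rays. At a residue put $v'=w=0$. The integrand is at most $|q|$ raised to the power
\begin{multline*}
\tfrac12(u'^TAu'-v'^TAv')+w^TA(u'+v')+\sum_j\big(\kappa N(v_j'-w_j)+\kappa^2N\max(-w_j,0)\big)\\
-O(1+|u'|+|v'|+|w|)\ \geq\ \tfrac14|u'|^2+\tfrac14\kappa N\sum_j(v_j'+|w_j|)-O(1).
\end{multline*}
Since $v_j'\geq\frac12$ on the contour, every term containing an integral tends to $0$. The remaining residues give
\begin{equation}\label{limit}
\lim_{N\to\infty}Z_{\gamma,N}=\Big(\frac c{2\pi i}\Big)^r\omega^{-\deg P}\Big(\frac{(\tilde q;\tilde q)_\infty}{(q)_\infty}\Big)^{r'}\cdot\frac{F(\gamma\tau)}{(q)_\infty^{r\kappa^2}}.
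\end{equation}
The factor before the dot continues to $\omega\in\C'$.

\emph{Conclusion.} Among the vectors $(Z_{\gamma,N_1+i})_{0\leq i<D}$, choose a maximal family independent over $\bigcup_x\M((x,\infty))$. A linear relation among these vectors persists for all $N$ by the recurrence, and so passes to the limit \eqref{limit}. Do this for both signs $\varepsilon$. We obtain $x_0\in\R$ and finitely many functions whose span over $\M((\max(x_0,\gamma^{-1}\infty),\infty))$ contains $F\circ\gamma$, for each $\gamma\in\Gamma(M)$ with $c\neq0$. Translating by a power of $T^M$, we may take $x_0=0$. The same argument for $\overline{F(-\bar\tau)}$ treats the half-lines $(-\infty,\min(1,\gamma^{-1}\infty))$. Hence Lemma \ref{free} applies, over $(0,1)$, to the sheaf generated by the sections $F\circ\gamma$ on $\PP\setminus\{\gamma^{-1}\infty\}$, $\gamma\in\Gamma(M)$.
\end{proof}

\section{Proofs of the Main Theorems}\label{proofs}

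Let $f$ be as in Theorem \ref{main}. Let $\cP$ be the set of primes with $a(p)\neq0$; we discard finitely many of its elements whenever convenient. The primitive Dirichlet characters which equal $1$ at all but finitely many $p\in\cP$ form a group $\mathcal X$. It is finite, because $\cP$ has positive upper density.

The $a(n)$ lie in a number field and have bounded denominators, and all conjugates of $f$ converge for $|q|<1$. Taking norms shows that the radius of convergence of $f$ is exactly $1$. If $f$ is rational, S\'ark\"ozy's theorem (see \cite{BBC}) gives $a(n)=n^m\chi(n)$ with $\chi$ periodic and multiplicative, which is case (1). So assume that $f$ is not rational. By the Borel--Dwork criterion \cite{Dw}, $f$ is then not meromorphic in a larger disc. Thus $f\notin\M(\R)$.

Let $U_p\phi:=\frac1p\sum_{i=0}^{p-1}\phi(\frac{\tau+i}p)$, and let $b(n)=a(n)n^{-m}$ for some $m\in\Z$. A periodic function $\phi$ has \emph{type $b$} if the expressions
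\begin{equation}\label{type}
\phi\circ T-\phi,\qquad \big(U_p^e\phi-b(p^e)\phi\big)\circ T^{1/p}-\big(U_p^e\phi-b(p^e)\phi\big)
\end{equation}
are constant for all prime powers $p^e$. By periodicity they then vanish. Each of them has the form $\sum\lambda_\nu\,\phi\circ\beta_\nu$ with $\lambda_\nu\in\C$ and $\beta_\nu\in B$. The Fourier coefficients of a holomorphic function of type $b$ satisfy $c(\pm n)=b(n)c(\pm1)$. As the radius of convergence is $1$, such a function on $\HH$, respectively $\HH^-$, has the form
\begin{equation}\label{unique}
c_0+c_1\sum_{n\geq1}b(n)q^{n},\qquad\text{respectively}\qquad c_0+c_1\sum_{n\geq1}b(n)q^{-n}.
\end{equation}

\subsection{Periodic bases}

Let $V\subset\F$ be generated by $1$ and all $f\circ\gamma$, $\gamma\in\Gamma$. It is a module by Proposition \ref{finite}. There is a smallest submodule of $\F$ containing $1$ and $f$, and it is stable under some $\Gamma(N)$. For $p\nmid N$ we have $\Gamma=\Gamma(N)\Gamma(p^e)$. So every $\Gamma(p^e)$-stable module containing $1$ and $f$ contains $V$.

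The cosets $[\delta\tau]:=\Q^\times\Gamma\delta$, with $\delta\in\mathrm{GL}_2^+(\Z[1/p])$, are the vertices of a tree \cite{Se}. The neighbours of $[\tau]$ are $[p\tau]$ and the $[(\tau+i)/p]$. For $u=[\delta\tau]$ put $V_u:=V\circ\delta$.

\begin{lemma}\label{tree}
Let $p\nmid N$ and let $v,v_0,v'$ be a path in the tree. Let $\mathcal C$ consist of $v$, $v'$, and their neighbours other than $v_0$. Then $V_u\subset\sum_{u'\in\mathcal C\setminus\{u\}}V_{u'}$ for all $u\in\mathcal C\setminus\{v,v'\}$. If $p\in\cP$, this also holds for $u=v$.
\end{lemma}
\begin{proof}
The group is transitive on such paths, so take $[\tau],[p\tau],[\tau+1/p]$. The second expression in \eqref{type}, with $\phi=f$, $b=a$ and $e=1$, vanishes. It has one term $f\circ\beta_u$ for each $u\in\mathcal C$, with nonzero coefficient in the stated cases. So $(\sum_{u'\neq u}V_{u'})\circ\beta_u^{-1}$ contains $1$ and $f$. It is stable under some $\Gamma(p^e)$, and hence contains $V$.
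\end{proof}

In particular, for each of the $p+1$ branches of the tree at $[\tau]$,
\begin{equation}\label{branch}
V\subset\sum V_u,\quad\text{with finitely many $u\neq[\tau]$, all in that branch.}
\end{equation}

The stalk at $\infty$ of a module $V'$, with the action of a power of $T$, is a linear difference system whose coefficients are meromorphic at $\infty$. We recall the classical theory \cite{Bi,PS}. There is a basis of formal solutions, each the product of $e^{\mathcal E(\tau)}$, a power of $\tau$, and a polynomial in $\log\tau$ over the Puiseux series in $1/\tau$. Here
$$
\mathcal E=\lambda\tau\log\tau+\mu\tau+\sum_{0<\nu<1}c_\nu\tau^\nu .
$$
The finite set of these \emph{exponential parts}, taken modulo $2\pi i\Q\tau$, does not depend on the power of $T$. In an exact sequence, the set for the middle term is the union of the other two.

If all exponential parts vanish, we call $V'$ \emph{regular}. Then a suitable power of $T$ acts, in a suitable basis, by a matrix $I+O(1/\tau)$. Such a system has a fundamental solution which, together with its inverse, is holomorphic and of polynomial growth outside a half-strip $\{\re\tau<C,\ |\im\tau|<C\}$. The equation continues this solution meromorphically to a cut plane.

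Call a section \emph{moderate} if its coordinates in a basis of $V'_\infty$ are holomorphic and of polynomial growth in a right half-plane. Let $W(V')=W^+(V')$ be the space of moderate periodic sections over $\R$. A moderate periodic scalar function is constant. So for regular modules we have
$$
V'|_\R=\M\otimes_\C W(V'),\qquad W(\M)=\C,
$$
and the functor $W$ is exact and commutes with $B$. Left half-planes give a functor $W^-$ with the same properties. For a cusp $x=\gamma^{-1}\infty$ put $W_x^\pm(V'):=W^\pm(V'\circ\gamma^{-1})\circ\gamma$.

\begin{lemma}\label{regular}
The module $V$ is regular.
\end{lemma}
\begin{proof}
The branch through $[\tau/p]$ consists of vertices $[(\tau+x)/p^e]$ with $e\geq1$. By \eqref{branch}, every exponential part of $V$ equals $\mathcal E(\tau/p^e)$ for some exponential part $\mathcal E$ of $V$ and some $e\geq1$. Iterating, we see that each is a dilate of an $\mathcal E$ with $\mathcal E(\tau/p^e)\equiv\mathcal E(\tau)$ for some $e\geq1$. This forces $\lambda=c_\nu=0$ and $\mu\in2\pi i\Q$.
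\end{proof}

All modules below are subquotients of direct sums of modules $V\circ\delta$, so they are regular at every cusp. Put $W:=W(V)$, $\bar V:=V/\M$ and $\bar W:=W(\bar V)=W/\C$. Enlarge $N$ so that all elements of $W^\pm(V)$ have period $N$. These elements are holomorphic on $\HH$, since they are moderate and periodic and $V_\infty$ has a basis of holomorphic functions. We write $w=\sum_{n\in\Z}c_w(n)q^{n/N}$. We will also use the following consequence of $W^\pm(\M)=\C$, for either fixed sign:
\begin{equation}\label{const}
\text{if }w_\nu\in W^\pm(V),\ \beta_\nu\in B\text{ and }\sum w_\nu\circ\beta_\nu\in\M(\R),\text{ then this sum is constant.}
\end{equation}

\subsection{Hecke operators}

Choose nonzero $n_1,\dots,n_R$ such that $w\mapsto(c_w(n_i))_i$ is an isomorphism $\bar W\to\C^R$. Discard from $\cP$ the divisors of $Nn_1\cdots n_R$.

For $p\in\cP$, take $v=[\tau]$, $v_0=[p\tau]$ and $v'=[p^2\tau]$ in Lemma \ref{tree}. Let $\mathcal D$ be the projection of the kernel of the summation map $\bigoplus_{u\in\mathcal C}\bar V_u\to\F/\M$ to
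$$
\bar V\oplus\bigoplus_{i=0}^{p-1}\bar V\circ\beta_i,\qquad\beta_i\tau:=\frac{\tau+Ni}p.
$$
By that lemma $\mathcal D$ maps onto $\bar V$, so $W(\mathcal D)$ maps onto $\bar W$. The omitted vertices are $[p^2\tau]$, $[p^3\tau]$ and the $[p\tau+i/p]$ with $0<i<p$. Hence for $(w,(w_i\circ\beta_i)_i)\in W(\mathcal D)$ the function $w+\sum w_i\circ\beta_i$ has period $N/p$. That is,
\begin{equation}\label{fourier}
\sum_ie(ni/p)\,c_{w_i}(n)=0,\qquad c_w(n)+\sum_ic_{w_i}(pn)=0\qquad(p\nmid n).
\end{equation}

\begin{lemma}\label{classes}
There are commuting operators $A_p\in\mathrm{GL}(\bar W)$, $p\in\cP$, such that $c_w(pn)=c_{A_pw}(n)$ for $p\nmid n$. Moreover, if $\ell$ is a large prime and $\ell\nmid r$, then
$$
\bar W_r:=\{w\in\bar W:c_w(n)=0\text{ for all }n\equiv r\!\!\pmod\ell\}=0 .
$$
\end{lemma}
\begin{proof}
By \eqref{fourier}, for each $w$ there is a $w'$ with $c_w(n)=c_{w'}(pn)$ for all $p\nmid n$. Thus $w'\mapsto(c_{w'}(pn_i))_i$ is onto $\C^R$, hence bijective, and $A_pw':=w$ defines an invertible operator. Evaluating $c_w(pp'n_i)$ in two ways shows that the $A_p$ commute.

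Let $\mu_1,\mu_2,\ldots:\cP\to\C^\times$ be their finitely many systems of eigenvalues. Since $\mathcal X$ is finite, for large $\ell$ no quotient $\mu_i/\mu_j$ agrees with a nontrivial character modulo $\ell$ at all but finitely many $p\in\cP$. Also assume that $\ell\nmid n_1\cdots n_R$. Each $\bar W_r$ is cut out by finitely many $n$. Remove their prime factors and $\ell$ from $\cP$, and let $\Lambda\subset\Q^\times$ be the group generated by the remaining primes. The case $i=j$ shows that $\Lambda$ maps onto $(\Z/\ell\Z)^\times$. For its prime generators we have $A_p\bar W_{pr}\subset\bar W_r$. Counting dimensions gives $A_t\bar W_{tr}=\bar W_r$ for $t\in\Lambda$, where $A_t$ is defined multiplicatively.

If $\bar W_r\neq0$, it contains a common eigenvector $w$ of the $A_t$ with $t\equiv1\pmod\ell$. The vectors $A_tw$, $t\in\Lambda$, span a sum of eigenlines whose characters differ by characters modulo $\ell$. By the choice of $\ell$ these characters coincide. So $w$ is an eigenvector of every $A_t$, and lies in every $\bar W_{r'}$. Then all $c_w(n_i)$ vanish, a contradiction.
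\end{proof}

Discard from $\cP$ the primes too small for Lemma \ref{classes}, and put $\delta_n\tau:=\tau/n$.

\begin{proposition}\label{iso}
For $p\in\cP$ there is an isomorphism $\iota_p:\bar V\circ\delta_p\to\bar V$, equivariant for $\Gamma^0(p)=\Gamma\cap\delta_p^{-1}\Gamma\delta_p$, with $\iota_p(w\circ\delta_p)=A_pw$. Moreover $f\in W$.
\end{proposition}
\begin{proof}
By \eqref{fourier} and Lemma \ref{classes}, we have $\sum_ie(ri/p)w_i=0$ for all $r\not\equiv0\pmod p$. So the $w_i$ are equal, and
\begin{equation}\label{diagonal}
W(\mathcal D)=\big\{(-pA_pw,(w\circ\beta_i)_i):w\in\bar W\big\}.
\end{equation}
Thus the projection of $\mathcal D$ to $\bar V\oplus\bar V\circ\delta_p$ is the graph of an isomorphism, which we call $-p\,\iota_p$.

The module $\mathcal D$ is stable under $\Gamma_0(p^2)$, the stabilizer of the path. Observe that a parabolic element which fixes $x$, and acts trivially on $W_x$ of a module, preserves every submodule. If $\delta$ is integral of determinant $1$ or $p$, then $\delta\bar T^{Np}\delta^{-1}$ is $\Gamma$-conjugate to a power of $T^N$. So $\bar T^{Np}$ acts trivially on $W_0(\bar V\circ\delta)$, and $\mathcal D$ is stable under $\langle\Gamma_0(p^2),\bar T^{Np}\rangle=\Gamma_0(p)$. In the same way the graph is stable under $\bar T^N$, which generates $\Gamma^0(p)$ together with $\Gamma_0(p)\cap\Gamma^0(p)$. This proves the equivariance.

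The group $\Gamma_0(p)$ is transitive on the possible vertices $v'$, so $\mathcal D$ does not depend on $v'$. Taking $v'=[\tau+1/p]$, we see that $(-pa(p)f,(f\circ\beta_i)_i)$ is a section of $\mathcal D$. Write $f\equiv\sum\phi_jw_j\pmod\M$, where $(w_j)$ is a basis of $\bar W$ and $\phi_j\in\M(\R)$. By \eqref{diagonal}, $\phi_j\circ\beta_i$ is independent of $i$. So $\phi_j$ has period $N/p$ for all $p\in\cP$, and is constant. Thus $f\equiv w\pmod\M$ for some nonconstant $w\in W$. By \eqref{const}, $w$ has type $a$. Now \eqref{unique} gives $f\in W$.
\end{proof}

\subsection{The transformation law}

The next step uses amalgams, as in an argument of Serre (see \cite{CDT}), and a choice of lower right entry as in Weil's converse theorem. Write $j=j_\gamma:=c\tau+d$, and let $\mathbf w$ be a column vector whose entries form a basis of $\bar W$.

\begin{proposition}\label{rigid}
There are an integer $M$ and constant matrices $H,Y$, with $Y$ nilpotent, such that for all $\gamma\in\Gamma(M)$ we have, in $\bar V$ over $\{j>0\}$,
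\begin{equation}\label{law}
\mathbf w\circ\gamma=j^H\exp(cY/j)\,\mathbf w .
\end{equation}
\end{proposition}
\begin{proof}
Put $s\cdot\delta_p:=\iota_p(s\circ\delta_p)$ for sections $s$ of $\bar V$. These operators commute, because the $A_p$ do. For a squarefree product $n$ of primes in $\cP$, conjugation by them turns the action of $\Gamma$ on $\bar V$ into an action of $\delta_n^{-1}\Gamma\delta_n$. By Proposition \ref{iso}, the actions for $n$ and $np$ agree on the intersection of the two groups. The group $\mathrm{SL}_2(\Z[1/n])$ acts on the product of the trees for $p\mid n$, with a cube as strict fundamental domain. It is therefore the amalgam of the vertex stabilizers along the edge stabilizers \cite[II.12.21]{BH}. Hence the action of $\Gamma$ on $\bar V$ extends to $\Delta:=\mathrm{SL}_2(\mathcal O)$, where $\mathcal O:=\Z[1/p:p\in\cP]$.

For $\delta\in\Delta$ write $\mathbf w\cdot\delta=\Omega_\delta(\tau)\mathbf w$ on each component of $\R\setminus\{\delta^{-1}\infty\}$. Then $\Omega_{\delta\delta'}(\tau)=\Omega_\delta(\delta'\tau)\Omega_{\delta'}(\tau)$. The action of $D_d:=\mat{1/d}00d\in\Delta$ is given by a morphism $\bar V\circ D_d\to\bar V$. So it preserves $\bar W$, and $E_d:=\Omega_{D_d}$ is constant. Conjugating $T^N$ by such elements gives $\Omega_{T^x}=I$ for all $x\in N\mathcal O$.

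Since $\bar T^y=ST^{-y}S^{-1}$, for $y\in N\mathcal O$ we obtain
$$
\Omega_{\bar T^y}(\tau)=\Psi(y,\tau):=\Omega_S(-1/\tau-y)\,\Omega_S(-1/\tau)^{-1}\qquad(\tau<0,\ 1+y\tau>0).
$$
The function $\Psi$ is meromorphic in both variables. Let $\mathcal U$ be the group of positive units $d\equiv1\pmod{N^2}$ of $\mathcal O$; it is dense in $\R_{>0}$. For $d\in\mathcal U$, $x\in N\mathcal U$ and $y=(d-1)/x$, the identity $\bar T^yT^x=T^{x/d}D_d\bar T^{y/d}$ gives
\begin{equation}\label{bruhat}
\Psi(y,\tau+x)=E_d\,\Psi(y/d,\tau)
\end{equation}
for $\tau<-x$ and $d$ near $1$. With $x=N$, this shows that the homomorphism $d\mapsto E_d$ is the restriction of an analytic function near $1$. So $E_d=d^H$ on $\mathcal U$ for some matrix $H$.

Let $\Psi_1(\tau):=\partial_y\Psi(0,\tau)$. Differentiating \eqref{bruhat} at $y=0$ gives $\Psi_1(\tau+x)=\Psi_1(\tau)+xH$ for a dense set of $x>0$. Hence $\Psi_1(\tau)=\tau H+Y$ with $Y$ constant. Differentiating the relation that comes from $D_d\bar T^y=\bar T^{d^2y}D_d$ gives $d^HYd^{-H}=d^2Y$, so $Y$ is nilpotent. By its definition, $\Psi$ satisfies $\partial_y\Psi=\Psi_1(\bar T^y\tau)\Psi$ and $\Psi(0,\tau)=I$. The solution is
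$$
\Psi(y,\tau)=(1+y\tau)^H\exp\big(yY/(1+y\tau)\big).
$$
By continuation this equals $\Omega_{\bar T^y}$ on the whole half-line $1+y\tau>0$. Thus $\Omega_\delta=j^H\exp(cY/j)$ on $\{j>0\}$ for every $\delta=T^{b/d}D_d\bar T^{c/d}$ with $b,c\in N\mathcal O$ and $d\in\mathcal U$.

Finally, let $M\geq3$ be divisible by $N^2$ and by the conductors of the elements of $\mathcal X$. Let $\gamma\in\Gamma(M)$ with $c\neq0$. Every character of $(\mathcal O/Nc\mathcal O)^\times$ which is trivial on $\cP$ is trivial at $d$. So $d+cx\in\mathcal U$ for some $x\in N\mathcal O$. The formula then holds for $\gamma T^x$, and hence for $\gamma$.
\end{proof}

We next remove the poles that $\M$ allows. Over an arc $I$ avoiding the cusps $x$ and $y$, bases of $W_x^\pm(V)$ and $W_y^\pm(V)$, with independent signs, are related by a \emph{transition matrix} with entries in $\M(I)$. The following argument is modelled on the study of rational period functions in \cite{CZ,Kn}.

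\begin{proposition}\label{poles}
No transition matrix has a pole in $I\cup\HH^-$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the $\Gamma$-stable set of all such poles. We first show that it consists of finitely many orbits. Let $\Theta_1$ relate $W_\infty^+$ to $W_\infty^-$ over $\R$, and let $\Theta_2$ relate $W_\infty^+$ to $W_0^-$ over $(0,\infty)$. Recall that the fundamental solutions are holomorphic and invertible outside half-strips. So the periodic matrices $\Theta_1^{\pm1}$ have finitely many poles modulo $N$, and $\Theta_2^{\pm1}$ have finitely many poles with $\re\tau\geq0\geq\im\tau$.

Fix $z\in I\cup\HH^-$. Joining $x$ to $y$ by a path of Farey edges avoiding $z$, and shrinking $I$, we write a transition matrix as a product of $\Gamma$-translates of $\Theta_1^{\pm1}$ and $\Theta_2^{\pm1}$. If an edge, drawn in $\HH^-$, separates $I$ from $z$, replace it by the other two sides of the adjacent triangle on the side of $z$. After finitely many steps no such edge remains. Then, at $z$, the matrix $\Theta_2$ is evaluated only in the above quadrant. This proves the finiteness.

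The functors $W_x^\pm$ are exact, so the transition matrices of a subquotient are blocks of those of the ambient module. By \eqref{branch}, for $z\in\Sigma$ and $p\nmid N$, every branch therefore contains a vertex $[\delta\tau]$ with $\delta z\in\Sigma$.

For irrational $z$ and large $p$ this is impossible. If $z$ is not quadratic, its stabilizer in $\mathrm{PGL}_2(\Q)$ is trivial, so only finitely many cosets $\Q^\times\Gamma\delta$ map $z$ into $\Sigma$. If $z$ is a root of a primitive integral binary quadratic form, this form has at most two zeros in $\PP^1(\mathbb F_p)$. On every other branch the discriminant of $\delta z$ is divisible by $p^2$, whereas only finitely many discriminants occur in $\Sigma$. Hence $\Sigma\subset\PP^1(\Q)$.

The same argument applies to the pairs $(z,x)$ for which $z$ is a pole of a matrix relating $W_x^+$ and $W_x^-$, using the form with roots $z$ and $x$. So $\Theta_1^{\pm1}$ have no real poles.

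Finally, call a Farey edge with endpoints in $\Q$ \emph{bad} if its transition matrix, or the inverse, has a pole at $\infty$. There are finitely many bad edges modulo translation. If an edge is bad, so is one of the two edges joining its endpoints to their mediant. This would give bad edges with unbounded denominators, so there are none. Thus $\infty\notin\Sigma$, and $\Sigma$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantum}]
Here we prove the theorem with $k\in\C$, using principal powers. That $k\in\Z$ is shown at the end of the next proof.

Let the matrices $H,Y$ act on $\bar W$ on the right, through the basis $\mathbf w$. Suppose that $\sum w_\nu\circ\beta_\nu$ is constant, where $\beta_\nu\tau=r_\nu\tau+x_\nu$. Compose with $\gamma$ in a sufficiently small congruence subgroup. The matrix $\beta_\nu\gamma\beta_\nu^{-1}$ has lower left entry $c/r_\nu$, and its automorphy factor at $\beta_\nu\tau$ is $j$. So \eqref{law} gives
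$$
\sum_\nu\big(w_\nu\,j^H\exp(cY/(r_\nu j))\big)\circ\beta_\nu\equiv0\pmod\M .
$$
A $\C$-basis of $W(\sum\bar V\circ\beta_\nu)$ is independent over $\M$. Hence this identity holds in that space for each numerical value $j>0$. It holds for infinitely many $c$, so for all $c$. Differentiating at $j=1$, $c=0$, we find that $\sum(w_\nu H)\circ\beta_\nu$ and $\sum r_\nu^{-1}(w_\nu Y)\circ\beta_\nu$ are constant.

Apply this to \eqref{type}. If $w$ has type $b(n)$, then $wH$ has type $b(n)$ and $wY$ has type $b(n)/n$. Let $m$ be maximal with $fY^m\neq0$. By \eqref{unique}, $fY^m$ is a multiple of $g=\sum a(n)n^{-m}q^n$, and $gH=kg$ for some $k\in\C$. Since $gY=0$, we obtain
\begin{equation}\label{plus}
g\circ\gamma\equiv j^kg\pmod\M\quad\text{over }\{j>0\},\qquad\gamma\in\Gamma(M).
\end{equation}

Now let $c>0$. Applying \eqref{plus} to quotients $\gamma_1\gamma_2^{-1}$ shows that the section $(-j)^{-k}g\circ\gamma$ of $\bar V$, near $-\infty$, does not depend on $\gamma$. It is therefore periodic, and it is moderate on the left. So it is the class of some $g^\flat\in W^-(V)$. Composing the relations \eqref{type} for $g$ with $\gamma$ as above, and using \eqref{const}, we see that $g^\flat$ has the same type as $g$. Hence $g^\flat=\epsilon g+c_0$ with $\epsilon\neq0$. Composing two elements with $c>0$ at a point where both automorphy factors are negative gives $\epsilon^2=1$.

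Thus $g$ lies in both $W^+(V)$ and $W^-(V)$, and $(\pm j)^k\psi^\pm_\gamma$ are entries of transition matrices. Proposition \ref{poles} gives the holomorphic continuation. We also see that $\psi_\gamma^+$ has polynomial growth outside a left half-strip, and $\psi_\gamma^-$ outside a right half-strip.
\end{proof}

\subsection{Construction of the automorphic form}

\begin{proof}[Proof of Theorem \ref{main}]
Write $g=\sum b(n)q^n$. Following an idea of Lewis and Zagier \cite{LZ}, we pass to the lower half-plane. For $\gamma\in\Gamma(M)$ with $c>0$ put
$$
h:=\psi_\gamma^--e^{-\pi ik}\psi_\gamma^+\qquad\text{on }\HH^- .
$$
This does not depend on $\gamma$. Indeed, by \eqref{plus} we have $\psi^\pm_{\gamma_1}-\psi^\pm_{\gamma_2}=(\pm j_{\gamma_2})^{-k}\phi$, with one function $\phi$ that is meromorphic across an arc containing $\infty$; and $(-j)^{-k}=e^{-\pi ik}j^{-k}$ on $\HH^-$. A relation $\sum\lambda_\nu\,g\circ\beta_\nu=0$ implies $\sum\lambda_\nu\,\psi^\pm_{\beta_\nu\gamma\beta_\nu^{-1}}\circ\beta_\nu=0$ for $\gamma$ in a small congruence subgroup. So $h$ has type $b$.

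Choose $\gamma_1\in\Gamma(M)$ such that $\gamma_1$ and $\gamma_2:=\gamma_1\gamma$ have positive lower left entries. On $\HH$ we have
$$
j^{-k}\psi^+_{\gamma_1}\circ\gamma=\psi^+_{\gamma_2}-\psi^+_\gamma,\qquad
j^{-k}\psi^-_{\gamma_1}\circ\gamma=\psi^-_{\gamma_2}-\epsilon\psi^+_\gamma .
$$
Continue the first identity across $\{j_{\gamma_2}>0\}$ and the second across $\{j>0>j_{\gamma_2}\}$. This gives
\begin{equation}\label{lower}
j^{-k}h\circ\gamma=h+(e^{-\pi ik}-\epsilon)\psi_\gamma^+\qquad\text{on }\HH^- .
\end{equation}

\emph{Case 1: $e^{-\pi ik}\neq\epsilon$.} Put $g^-:=h/(e^{-\pi ik}-\epsilon)$. By \eqref{lower}, the two equations defining $\psi_\gamma^\pm$ hold on $\HH^-$ with $g^-$ in place of $g$. Write $\epsilon=(-1)^{k_0}$ with $k_0\in\{0,1\}$. The hyperfunction $u:=g(x+i0)-g^-(x-i0)$ then satisfies
$$
u\circ\gamma=|j|^k\operatorname{sgn}(j)^{k_0}\,u\qquad\text{on }\R\setminus\{-d/c\}.
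$$
So it extends uniquely to a $\Gamma(M)$-invariant hyperfunction vector in the principal series with this automorphy factor. That representation is irreducible, because $e^{-\pi ik}\neq\epsilon$. The Poisson transform in weight $k_0$ is therefore injective. It sends $u$ to a $\Gamma(M)$-invariant Laplace eigenfunction $F$ of weight $k_0$ and eigenvalue $\frac k2(1-\frac k2)$.

\emph{Case 2: $k\in\Z$ and $\epsilon=(-1)^k$.} If $k\leq0$, Bol's identity lets us replace $b(n)$ by $b(n)n^{1-k}$ and $k$ by $2-k$. So assume that $k\geq1$. If $h\neq0$, then \eqref{lower} and \eqref{unique} show that $h(-\tau)=c_1g+c_0$ is modular of weight $k$, with $c_1\neq0$.

If $h=0$, then $\psi_\gamma:=\psi_\gamma^+=\epsilon\psi_\gamma^-$ is holomorphic on $\C\setminus\{-d/c\}$, with at most a pole at $\infty$. The cocycle relations
$$
\psi_\gamma=-j^{-k}\psi_{\gamma^{-1}}\circ\gamma,\qquad
\psi_{\gamma_1}-\psi_{\gamma_2}=j_{\gamma_2}^{-k}\,\psi_{\gamma_1\gamma_2^{-1}}\circ\gamma_2
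$$
extend this to all $c\neq0$. The second relation also shows that the expansion of $\psi_\gamma$ at $\infty$, modulo $O(\tau^{-k})$, is independent of $\gamma$. So this expansion is invariant under $T^M$, and has the form $c_0+c_2\tau^{1-k}$. After adding a constant to $g$, we have $\psi_\gamma=O(\tau^{-\max(1,k-1)})$. By the first relation, $\psi_\gamma$ then has at most a simple pole at $-d/c$, and no pole if $k=1$. Hence $\psi_\gamma=0$ if $k\neq2$, and $\psi_\gamma=c_2c/j$ if $k=2$.

Thus in Case 2 some function $u=F:=g+C_0+C_1/\im\tau$ is modular of weight $k$ on $\Gamma(M)$, where $C_1=0$ unless $k=2$. It is annihilated by the weight $k$ Laplacian.

\emph{Hecke eigenvalues.} In both cases $u$ satisfies the relations \eqref{type}, so it is invariant under $\Gamma_1(M)$. (A hyperfunction invariant under a congruence subgroup is determined by its restriction to $\R$.) For $p\nmid M$, the Hecke operator is
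$$
\mathsf T_pu=U_pu+p^{k-1}(\langle p\rangle u)(p\,\cdot),
$$
where $\langle p\rangle$ is the diamond operator. Then $\mathsf T_pu-b(p)u$ is invariant under $\Gamma_1(M)$ and $T^{1/p}$. These generate a dense subgroup of $\mathrm{SL}_2(\R)$, which has no nonzero invariants in either case. So $\mathsf T_pu=b(p)u$.

It follows that $p^{k-1}\langle p\rangle u=b(p)U_pu-U_p^2u$. This differs from $(b(p)^2-b(p^2))u$ by an invariant of period $1/p$, which again vanishes. So $\langle p\rangle u=\chi(p)u$ for a Dirichlet character $\chi$, and
\begin{equation}\label{euler}
\sum_{e\geq0}b(p^e)X^e=\big(1-b(p)X+\chi(p)p^{k-1}X^2\big)^{-1}.
\end{equation}

\emph{Growth.} Fix a prime $p\equiv1\pmod M$. Then $\mathsf T_p$ commutes with $\Gamma$, so every $\Gamma$-translate of $F$ satisfies the same Hecke relation. Let $\mu(y)$ be the maximum of the absolute value of such a translate on $\im\tau=y$. The relation gives $\mu(py)\ll\mu(y)+\mu(y/p)$. Hence $F$ has polynomial growth at every cusp, and is an automorphic form.

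A Hecke eigenform on $\mathrm{GL}_2$ is either cuspidal or has the eigenvalues of an Eisenstein series \cite{Ll}. So either $F$ is a cusp form and the $b(p)$ are the eigenvalues of a newform, or $b(p)=\chi_1(p)+\chi_2(p)p^{k-1}$ for Dirichlet characters with $\chi_1\chi_2=\chi$.

By \eqref{euler}, $p^k$ lies in one number field for all $p\nmid M$. The six exponentials theorem \cite{La} gives $k\in\Q$. Since only finitely many primes ramify in that field, $k\in\Z$. Finally, suppose that $F$ is cuspidal in Case 1. Then $\frac k2(1-\frac k2)>0$, so $k=1$, and the eigenvalue is $1/4$. The condition $e^{-\pi ik}\neq\epsilon$ gives $k_0=0$. This proves Theorem \ref{main} and completes Theorem \ref{quantum}.
\end{proof}

\subsection{Proof of the Corollaries}

Consider an Artin $L$-function over $\Q$ of degree $d$. Its coefficient at every completely split prime is $d$, and almost all of its Euler factors have degree $d$. If it comes from a $q$-hypergeometric series, Theorem \ref{main} gives $d\leq2$. This applies to $L(s,\xi)$, with $d=[K:\Q]$. The remaining assertion of Corollary \ref{fields} is proved in Section \ref{real}.

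We turn to Corollary \ref{galois}. In case (1) clearly $m=0$. In the other cases $|a(p)^2-a(p^2)|=p^w$ for all large $p$, with a fixed integer $w$. This quantity is an integer and is $O(p^{2\theta})$, so $w=0$.

In case (2) we get $m'=-m$. For $p$ congruent to $1$ modulo both conductors, $a(p)=p^m+p^{-m}$ is an integer, so $m=0$.

In case (3) the $a(p)$ are the unitarily normalized eigenvalues of $F$. In weight at least $2$, the limiting distribution of their absolute values has no atom outside $0$. This is due to Hecke for CM forms, and is the Sato--Tate theorem \cite{BGHT} otherwise. But $|a(p)|\in\{1,2\}$ for $p\in\cP$. So the weight is $1$, and $\rho$ exists by the theorem of Deligne and Serre \cite{DS}.

In case (4) we get $m=0$. A Maass newform with integer eigenvalues comes from a dihedral or tetrahedral Artin representation, by a theorem of Sarnak \cite{Sa}. \qed

\section{Hypergeometric realizations}\label{real}

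We prove Proposition \ref{converse}. The class in Definition \ref{def} is closed under products. It allows periodic algebraic weights, since these are combinations of the functions $e(\alpha\cdot n)$. It is also closed under $q\,d/dq$, because
$$
q\frac d{dq}\log(\zeta q^a;q^d)_L=-\sum_{0\leq i<L}\ \sum_{l\geq1}(a+di)\,\zeta^lq^{(a+di)l}.
$$
So in types (3) and (4) we may take $m=0$.

\subsection{Types (1) and (2)}
Use $\sum_{n\geq1}\chi(n)n^mq^n$ and $\sum_{n,l\geq1}\chi(n)\chi'(l)n^ml^{m'}q^{nl}$.

\subsection{Type (3)}
Khuri-Makdisi \cite{KM} proved that, for $N\geq3$, every modular form of weight at least $2$ on $\Gamma(N)$ is a polynomial in Eisenstein series of weight $1$. These are spanned by series of the form $c_0+\sum_{n,l\geq1}\phi(n,l)q^{nl/N}$, with $c_0$ algebraic and $\phi$ periodic and algebraic. Apply this to $q(q)_\infty^{24}F$. Its coefficients are algebraic, so the polynomial may be taken over $\overline\Q$. Now divide by $q(q)_\infty^{24}$.

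\subsection{Quadratic fields}
Let $K$ be real quadratic. The integral ideals in a narrow class correspond to the totally positive elements of a lattice, modulo totally positive units. A half-open rational cone is a fundamental domain for these units. On it the norm is a positive quadratic form and $\xi$ is periodic. So $\sum\xi(\mathbf a)q^{\mathcal N(\mathbf a)}$ is a finite combination of Hecke-type sums, which fall under Definition \ref{def}. For imaginary quadratic $K$ the same series is, up to a constant, a combination of binary theta series. This completes the proofs of Proposition \ref{converse} and Corollary \ref{fields}.

\end{document}
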